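\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\br}{\langle\xi\rangle}

\begin{document}

\title{On realizing links of minimal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The paper asks which manifolds can be the link of an isolated singular point of a minimal
submanifold. We show that in dimensions at least three all of them can. Every closed smooth
$n$-manifold with $n\geq3$, orientable or not, is the link of an isolated singularity of an embedded
minimal submanifold in a flat Euclidean space whose dimension depends only on $n$. The same is true
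at any point of any Riemannian manifold of that dimension or higher. The tangent cone is unique and
is a multiplicity one union of planes through a line. As a consequence, every compact manifold of
dimension at least four, with its boundary coned off, is a stationary variety for some metric in
any given conformal class on a manifold of large dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A minimal submanifold with an isolated singular point $o$ typically meets all small spheres about $o$
in one and the same closed manifold, the link of the singularity. The link records the local topology
at $o$. For real algebraic sets the possible links are known: by Akbulut and King \cite{AK} they are
the manifolds that bound. For minimal submanifolds the main source of examples has been cones, whose
links are minimal submanifolds of round spheres. This gives all orientable surfaces \cite{Law} and
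many families in higher dimensions, such as those of \cite{HsL,HK}. To our knowledge, it is not known
whether every closed manifold is minimal in a round sphere.

Once a local model is given, much can be done with it. Caffarelli, Hardt and Simon \cite{CHS}
perturbed cones to non-conical minimal hypersurfaces, and N. Smale \cite{Sm} placed conical
singularities on closed homologically minimizing hypersurfaces. Zhang \cite{Z} showed that a
calibration near the singular point of a homologically nontrivial cycle extends to a global one after
a change of metric away from that point. Simon \cite{Si} and Liu \cite{Liu} used specially designed
smooth metrics to prescribe the singular set. These results leave open which local topological types
exist in the first place.

In this paper we settle that question for stationary varieties with links of dimension $n\geq3$.
Theorem \ref{main} says that
\emph{every closed smooth $n$-manifold is the link of an isolated singular point of an embedded
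minimal submanifold of $\R^{N+1}$, where $N=(2n+1)(n^2+1)$.}
There is no condition on orientability, cobordism class, characteristic classes, fundamental group or
smooth structure. The metric is not adapted to the example, and the construction works at a
prescribed point of any Riemannian manifold of dimension at least $N+1$. In Corollary \ref{global}
the examples are closed up by a conformal change of metric away from the singular points. They are
stationary but not area-minimizing, so the corresponding question for calibrated currents is not
answered here.

The proof has a smooth part and a singular part. In \S\ref{SC} we embed the given manifold $M$ with
nowhere vanishing mean curvature, and attach a very large number of planes to it through very small
necks. Together the necks cancel the mean curvature. Topologically each of them only removes a point.
Each neck also resists displacements of $M$ like a spring, and this makes the Jacobi operator
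invertible. The outcome is a complete minimal submanifold $E$ with planar ends and no decaying Jacobi
fields. Adding a planar end through a small catenoid goes back to Fakhi and Pacard \cite{FP}, and
lattices of catenoids appear in the doublings of Kapouleas and Yang \cite{KY}. Our linear estimate is
a vector-valued form of the ``strange term'' of Cioranescu and Murat \cite{CM}.

In \S\ref{SS} we place $y^2E$ at height $y>0$, and continue its ends as disjoint sheets past $y=0$.
The sheets put the missing points back, so the link is $M$. The idea of shrinking a smooth model along
an axis is taken from Sz\'ekelyhidi \cite{Sz}, who used it for hypersurfaces, and it was adapted to
special Lagrangians by Ye \cite{Ye}. Their models are stable. Ours is not, and the Jacobi operator of
$\R\times E$ has bounded oscillating solutions. We therefore solve the equation to infinite order
first. The oscillating modes are then integrated outward from the singular point, in a space with a
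very large weight.

\section{Preliminaries}\label{P}

Throughout, $n\geq3$. We fix a smooth function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to
$0$ on $[2,\infty)$.

\begin{defn}
Let $B$ be a small geodesic ball about $o$ in a Riemannian manifold. A relatively closed set
$S\subset B$ containing $o$ is a \textbf{minimal submanifold with link $M$ at $o$} if $S-o$ is a
smooth embedded minimal submanifold which meets each geodesic sphere about $o$ transversally in a
manifold diffeomorphic to $M$.
\end{defn}

Such an $S$ is homeomorphic to the open cone over $M$.

Let $\Sigma$ be a submanifold of a Euclidean space, with second fundamental form $A$ and mean curvature
vector $H$. Normal fields are regarded as vector-valued functions, and $\nabla$ and $\Delta$ act on
their components. The Jacobi operator is
$Lu=\Delta^\perp u+\sum\langle A_{ab},u\rangle A_{ab}$. We have
\begin{equation}\label{kato}
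\Delta u-Lu=A*\nabla u+\nabla A*u+A*A*u,\qquad \Delta|u|\geq-|Lu|-|A|^2|u|,
\end{equation}
the inequality in the weak sense.

\begin{defn}
A positive function $R$ on $\Sigma$ is a \textbf{scale function} if $|\nabla^kA|\leq C_kR^{-k-1}$ for
all $k$, and $R$ is comparable to $R(x)$ on the intrinsic ball of radius $cR(x)$ about $x$. Here $c$ is
a small fixed constant. We write $|u|_k(x)$ for the $C^{k,1/2}$ norm of $u$ on this ball, computed
after the ball is dilated by $R(x)^{-1}$.
\end{defn}

Let $\cH(u)$ be the mean curvature vector of the immersion $x\mapsto x+u(x)$, projected to the normal
space of $\Sigma$ at $x$. If $|\nabla u|$ is small, the immersion is minimal exactly when $\cH(u)=0$.
The expression $\cH(u)$ is smooth in the tangent plane and in $\nabla u$, and linear in
$(A,\nabla^2u)$. Hence $\cH(u)=H+Lu+Q(u)$, where $Q(0)=0$ and
\begin{equation}\label{Q}
|Q(u)-Q(v)|_0\leq CR^{-1}\big(|\nabla u|_1+|\nabla v|_1\big)\,|\nabla(u-v)|_1
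\end{equation}
as long as $|\nabla u|_1$ and $|\nabla v|_1$ are small.

\begin{defn}\label{ends}
An $n$-dimensional submanifold $E\subset\R^N$ has \textbf{planar ends} if it is the union of a compact
part and finitely many graphs
$$\{x+b_j+q_j(x):x\in P_j,\ |x|\geq R_1\},\qquad |\nabla^kq_j|\leq C_k|x|^{2-n-k}.$$
Here $P_j$ is a linear $n$-plane and $b_j,q_j(x)\in P_j^\perp$. The \textbf{compactification} of $E$
is obtained by adding the point at infinity of each $P_j$. We call $E$ \textbf{nondegenerate} if
$Lu=0$ has no nonzero solution tending to zero at infinity.
\end{defn}

On such an $E$ the function $\br=(1+|\xi|^2)^{1/2}$, $\xi\in E$, is a scale function.

\begin{lem}\label{decay}
Suppose $E$ has planar ends.

(a) If on an end $|u|\leq1$, $u\to0$ at infinity and $|Lu|\leq|x|^{-n-1}$, then $|u|\leq C|x|^{2-n}$.

(b) The operator $L$ from $\{u:\sup\br^{1/2}|u|_2<\infty\}$ to $\{f:\sup\br^{5/2}|f|_0<\infty\}$ is
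Fredholm of index zero. It is an isomorphism if $E$ is nondegenerate.
\end{lem}

\begin{proof}
By \eqref{kato}, $\Delta|u|\geq-C|x|^{-n-1}$. A multiple of $|x|^{2-n}-|x|^{1-n}$ is therefore a
barrier far out, and this gives (a). On the ends $L$ is asymptotic to the flat Laplacian. A formally
self-adjoint operator of Laplace type with this property is Fredholm of index zero for every decay
rate in $(2-n,0)$; see \cite{LM,Ba}, and \cite{Ma} for H\"older spaces. This gives (b).
\end{proof}

\section{Smooth case}\label{SC}

The aim of this section is Theorem \ref{smooth}. What \S\ref{SS} needs most from it is the
nondegeneracy, which comes from Lemma \ref{spring}.

\subsection{The neck}\label{neck}
For $\mu\geq0$ let $\zeta(h)\in\mathbb C$ solve
$$\zeta''=(n-1)|\zeta|^{2n-4}\zeta,\qquad \zeta(0)=(1+\mu^2)^{\frac1{2n-2}},\qquad \zeta'(0)=i\mu .$$
Then $|\zeta'|^2+1=|\zeta|^{2n-2}$ and $(\arg\zeta)'=\mu|\zeta|^{-2}$. Put
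$$\cC_\mu=\{(\theta\operatorname{Re}\zeta(h),\ \theta\operatorname{Im}\zeta(h),\ h):\theta\in S^{n-1}\}
\subset\R^n\times\R^n\times\R\subset\R^N ,$$
and let $e$ be the unit vector in the $h$ direction. The Laplacian of $\cC_\mu$ is
$|\zeta|^{2-2n}\partial_h^2+|\zeta|^{-2}\Delta_{S^{n-1}}$. So the coordinates are harmonic and
$\cC_\mu$ is an embedded minimal submanifold. For $\mu=0$ it is the usual catenoid.

Since $n\geq3$, the solution lives on a bounded interval $|h|<\ell/2$. Near its endpoints
$\ell/2-|h|=\frac1{n-2}|\zeta|^{2-n}+O(|\zeta|^{4-3n})$, and $\arg\zeta$ is within $O(|\zeta|^{-n})$ of
its limit. Thus $\cC_\mu$ has two planar ends. After a rigid motion they are asymptotic to
$$P^-=\{(x,0,0)\}\qquad\text{and}\qquad P^+=\{(x\cos\vartheta,\ x\sin\vartheta,\ \ell)\},$$
where $0<\vartheta<\pi/2$ for small $\mu>0$. The lower end is the graph of
\begin{equation}\label{lower}
\frac{|x|^{2-n}}{n-2}\,e+O(|x|^{1-n}).
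\end{equation}

\begin{lem}\label{nd}
For small $\mu>0$ the neck $\cC_\mu$ is nondegenerate.
\end{lem}

\begin{proof}
We first recall why the decaying Jacobi fields of the catenoid $\cC_0$ are the translations parallel to
$P^-$. Components orthogonal to the span of $\cC_0$ are decaying harmonic functions, so they vanish.
Expand the remaining component in spherical harmonics. In degree $0$ the solutions are spanned by the
vertical translation and the dilation, and no combination decays at both ends. In degree $1$ they are
spanned by horizontal translations, whose radial factor is positive, and by rotations, which grow. In
higher degrees a decaying radial factor decays faster than this positive one. The maximum principle
applied to their ratio shows that it vanishes.

For Jacobi fields $u,v$ on $\cC_\mu$ the number
$$W(u,v)=\int_{\{h=\mathrm{const}\}}\langle u,\partial_\nu v\rangle-\langle v,\partial_\nu u\rangle$$
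does not depend on $h$. By Lemma \ref{decay}(a) it is zero if $u$ and $v$ both tend to zero along one
of the ends. Let $\mu>0$ and let $u$ decay at both ends. A translation parallel to $P^+$ or $P^-$ gives
a Jacobi field that decays along that end. The two planes are transverse, so $W(u,v)=0$ for every
translation $v$ in $\R^n\times\R^n$. Next let $a\in\R^n\times\R^n$ be orthogonal to $P^\pm$. The
rotation in the $(a,e)$ plane about a point of $P^\pm$ fixes $P^\pm$ pointwise, so its Jacobi field
also decays along that end. Such vectors $a$ span $\R^n\times\R^n$, and moving the center along the
$h$ axis only adds a horizontal translation. Hence $W(u,v)=0$ for the rotation $v$ about the origin in
every $(a,e)$ plane.

Suppose such fields $u$ exist, with $\sup|u|=1$, for a sequence $\mu\to0$. By Lemma \ref{decay}(a) a
subsequence converges to a nonzero decaying Jacobi field of $\cC_0$, that is, to a translation by some
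$a\neq0$. Its Wronskian with the rotation in the $(a,e)$ plane is zero. This is impossible, because
their radial factors are independent solutions of one ordinary differential equation.
\end{proof}

Fix such a $\mu$ and write $\cC=\cC_\mu$.

\begin{lem}\label{cap}
For each $U\perp P^-$ there is a unique Jacobi field $J_U$ on $\cC$ tending to $U$ on the lower end and
to $0$ on the upper end. On the lower end
$$\int_{|x|=T}\partial_{|x|}J_U=\Gamma U+O(|U|/T).$$
The map $\Gamma$ is symmetric and nonnegative on $(P^-)^\perp$, and its kernel is $0\times\R^n\times0$.
\end{lem}

\begin{proof}
Uniqueness is Lemma \ref{nd}. If $U\in0\times\R^n\times0$, take a translation parallel to $P^+$. Its
normal part is $U+O(|x|^{1-n})$. If $U=e$, take $-\ell^{-1}$ times the dilation about $(0,0,\ell)$. By
\eqref{lower} its normal part is $\big(1-\frac{n-1}{(n-2)\ell}|x|^{2-n}\big)e+O(|x|^{1-n})$. If
$U\perp\R^{2n+1}$, take $(1-h/\ell)U$. On these three subspaces $\Gamma$ equals $|S^{n-1}|/\ell$ times
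$0$, $n-1$ and $1$ respectively.
\end{proof}

\subsection{Gluing of necks}\label{glue}
Let $M$ be a closed $n$-manifold. Embed it in the unit sphere of $V=\R^{2n+1}$. Its mean curvature
vector $H_M$ in $V$ then vanishes nowhere. We work in
$$\R^N=V\oplus(V\otimes\R^{n^2}),\qquad N=(2n+1)(n^2+1).$$
Let $d>0$ be small and put $\rho=d^{n/(n-1)}$. Then
$$d^n=\rho^{n-1},\qquad \rho\ll d\ll\sqrt\rho .$$
In this section constants do not depend on $d$, and $o(1)$ refers to $d\to0$.

Take a maximal $d$-separated set $\{p_j\}$ in $M$, with Voronoi cells $V_j$. Define
$$e_j=-\frac{H_M(p_j)}{|H_M(p_j)|},\qquad |S^{n-1}|\,\rho_j^{\,n-1}=|H_M(p_j)|\operatorname{vol}V_j .$$
Each $\rho_j$ is comparable to $\rho$. Mark a maximal $10d$-separated subset of $\{p_j\}$. Every ball of
radius $20d$ in $M$ contains marked and unmarked points. Choose unit vectors $\omega_j\in\R^{n^2}$,
within angle $\pi/8$ of the first basis vector if $p_j$ is marked and of the second otherwise. There
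are $O(d^{-n})$ points, so we can arrange
\begin{equation}\label{omega}
|\omega_i\pm\omega_j|\geq c\,d^{\,n/(n^2-1)}\gg\rho/d\qquad(i\neq j).
\end{equation}

Identify $\R^n$ with $T_{p_j}M$ and let $\cC_j$ be the image of $\cC$ under
$$(x,x',h)\mapsto p_j+\rho_j(x+x'\otimes\omega_j+he_j).$$
Write $\Gamma_j$ for the corresponding copy of $\Gamma$. Its kernel is $T_{p_j}M\otimes\omega_j$.

Near $p_j$ the manifold $M$ is the graph of a map $g_j=O(|x|^2)$ over $T_{p_j}M$. The lower end of
$\cC_j$ is the graph of a map $c_j$ over $|x|\geq R_0\rho$, with $R_0$ a large constant. Replace the
part of $M$ over $|x|\leq d/4$ by the graph of
$$\big(1-\chi(|x|/R_0\rho)\big)g_j+\chi(8|x|/d)\,c_j\qquad\text{over } R_0\rho\leq|x|\leq d/4,$$
together with the part of $\cC_j$ that is not in its lower end. We call the latter the $j$-th
\emph{wing}. Let $\Sigma$ be the resulting submanifold. The complement of the wings is the \emph{body}.
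We identify it with $M$ minus small discs.

We take $R=|x|$ on the graphs above, $R=d/4$ on the rest of the body, and
$R=\rho+|\,\cdot-p_j|$ on the $j$-th wing. This is a scale function. More precisely,
\begin{equation}\label{Abound}
|A|_k\leq C_k\big(\mathbf 1+\rho^{n-1}R^{-n}\big),
\end{equation}
where $\mathbf 1$ is the indicator function of the body.

\begin{lem}\label{approx}
The submanifold $\Sigma$ has planar ends, its compactification is diffeomorphic to $M$, and the
following hold.

(a) $H=0$ on the wings, $|H|_0\leq C$, and the integral of $H$ over the part of the body in $V_j$ is
$o(d^n)$, uniformly in $j$.

(b) $\Sigma$ is embedded. For points at Euclidean distance at most $\rho$, the intrinsic distance is at
most $C$ times the Euclidean one.

(c) The asymptotic planes of the wings are disjoint, and no two have a common direction.
\end{lem}

\begin{proof}
A compactified wing is an $O(n)$-invariant disc attached in the standard way, so the compactification
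is $M$.

(a) The graph of $c_j$ is minimal. Adding the term with $g_j$ changes its mean curvature by
$O(1+|x||\nabla^2c_j|)=O(1)$. Where $c_j$ is cut off, $|\nabla^2(\chi c_j)|\leq C\rho^{n-1}d^{-n}=C$. The
H\"older norms are bounded in the same way. Fix a small $\varepsilon>0$. On the part of $V_j$ outside
$\{|x|<\varepsilon d\}$ we have $H=H_M(p_j)+\Delta_x(\chi c_j)+o(1)$. By \eqref{lower} and the
divergence theorem, the integral of $\Delta_x(\chi c_j)$ there is
$|S^{n-1}|\rho_j^{n-1}e_j+o(d^n)$. This cancels $H_M(p_j)\operatorname{vol}V_j$. What is left is
$O(\varepsilon^nd^n)+o(d^n)$.

(b), (c) A point of the $j$-th wing, or of its asymptotic plane, has the form
$$p_j+x\cos\vartheta+(x\otimes\omega_j)\sin\vartheta+O(\rho),\qquad x\in T_{p_j}M.$$
Suppose two such points, with different indices and with parameters $x,x'$, are within $\rho$ of each
other. Their components in $V$ show that $\max(|x|,|x'|)\geq cd$. By \eqref{omega} their tensor
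components then differ by much more than $\rho$, a contradiction. The tensor components also show that
the planes have no common direction. The body has tensor component $O(\rho)$. So it comes within $\rho$
of the $j$-th wing only at distance $O(\rho)$ from $p_j$, where $\Sigma$ is smoothly close to the
embedded neck $\cC_j$ at scale $\rho$. The body and each wing satisfy (b) separately.
\end{proof}

\subsection{The Jacobi operator}\label{jac}
Put
$$w_0=\rho^{n-1}R^{-n-1}+\rho^{-1}\mathbf 1,\qquad w_1=\rho^{n-2}R^{1-n}+\rho^{-1/2}\mathbf 1 .$$
For normal fields $u$ tending to zero at infinity, and for right hand sides $f$, define
$$\|u\|=\sup|u|+\sup\frac{|\nabla u|_1}{w_1},\qquad \|f\|'=\sup\frac{|f|_0}{w_0}.$$
By Lemma \ref{approx}(a), $\|H\|'\leq C\rho$.

\begin{lem}\label{grad}
$\|u\|\leq C\big(\sup|u|+\|Lu\|'\big)$.
\end{lem}

\begin{proof}
Assume $\sup|u|+\|Lu\|'=1$. Since $R^2w_0\leq C$, Schauder estimates give $|u|_2\leq C$. By
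\eqref{kato} and \eqref{Abound}, $|\Delta u|_0\leq Cw_0$. On the body the metrics of $\Sigma$ and $M$
differ by $O((\rho/R)^{n-1})$, so there
\begin{equation}\label{body}
|\Delta_Mu-Lu|\leq C\big(R^{-1}+\rho^{n-1}R^{-n-1}\big).
\end{equation}
On the wings Lemma \ref{decay}(a) gives $|u|\leq C(\rho/R)^{n-2}$, and hence $|\nabla u|\leq Cw_1$.

On the body, cut $u$ off where $R$ is comparable to $\rho$ and extend it by zero to a function
$\tilde u$ on $M$. Then $|\Delta_M\tilde u|\leq Cw_0$. Green's representation on a ball of radius
$\sqrt\rho$ gives
$$|\nabla\tilde u(x)|\leq C\rho^{-1/2}+C\int_{B_{\sqrt\rho}(x)\cap\text{body}}
\operatorname{dist}(x,x')^{1-n}\,w_0(x')\,dx'.$$
The term $\rho^{-1}$ of $w_0$ contributes $C\rho^{-1/2}$. The other term has integral at most
$C\rho^{n-2}=Cd^n/\rho$ over each cell. So the cells not containing $x$ contribute $C\rho^{-1/2}$ as
well, and the cell containing $x$ contributes $C\rho^{n-2}R^{1-n}$. Thus $|\nabla u|\leq Cw_1$
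everywhere. Since $Rw_0\leq Cw_1$, Schauder estimates for $u$ minus a constant finish the proof.
\end{proof}

\begin{lem}\label{spring}
Consider a sequence $d\to0$ and normal fields $u$ with $\|u\|\leq C$ and
$$Lu=f+\lambda\rho^{-1}H,\qquad \|f\|'\to0,\qquad |\lambda|\leq1 .$$
Then $\sup|u|_2\to0$.
\end{lem}

\begin{proof}
We have $R^2|Lu|_0\to0$ uniformly, so it is enough to prove $\sup|u|\to0$. Choose a point $p_{j_0}$ such
that $|u|$ attains its maximum on the cell or wing of $p_{j_0}$. Dilate $M$ about this point by
$\rho^{-1/2}$. Along a subsequence it converges to a plane $\R^n$.

On the part of the body where $R\geq d/10$, the bound $|\nabla u|\leq Cw_1\leq C\rho^{-1/2}$ makes $u$
uniformly Lipschitz in the dilated metric. So a subsequence converges there to a bounded Lipschitz
function $v$ on $\R^n$. Integrating $|\nabla u|\leq Cw_1$ toward the necks gives
\begin{equation}\label{near}
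|u-v|\leq C(\rho/R)^{n-2}+o(1)
\end{equation}
on the body, locally uniformly in the dilated metric.

Take any sequence of points $p_j$ converging to some $z\in\R^n$ in the dilated picture, and rescale the
$j$-th neck to unit size. Along a subsequence $u$ converges to a Jacobi field on $\cC$. It tends to $0$
on the upper end, and by \eqref{near} it tends to $v(z)$ on the lower end. So $v(z)$ is normal to $\R^n$
and the limit is $J_{v(z)}$. By Lemma \ref{cap}, for each fixed large $T$,
\begin{equation}\label{flux}
\int_{|x|=T\rho_j}\partial_{|x|}u=\rho_j^{n-2}\big(\Gamma_jv(p_j)+O(1/T)+o(1)\big),
\end{equation}
locally uniformly. Here $\Gamma_j$ is extended by zero on $T_{p_j}M$.

Let $\varphi$ be a test function on $\R^n$, transplanted to $M$ at scale $\sqrt\rho$. Its support meets
$O(\rho^{1-n/2})$ cells. Apply Green's formula to $u$ and $\varphi$ on $M$ minus the discs
$|x|<T\rho_j$, and multiply by $\rho^{1-n/2}$. We estimate $\int\varphi\Delta_Mu$ one cell at a time.
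The term $f$ gives $o(\rho^{n-2})$. By Lemma \ref{approx}(a) and $d\ll\sqrt\rho$, the term
$\lambda\rho^{-1}H$ gives $o(d^n/\rho)=o(\rho^{n-2})$. The right side of \eqref{body} gives
$O(\rho^{n-2}/T)$. The boundary term $\int u\,\partial_{|x|}\varphi$ is $o(\rho^{n-2})$, and the other
boundary term is given by \eqref{flux}. Letting $d\to0$ and then $T\to\infty$, we find
$$\Delta v=\mathcal Vv\quad\text{on }\R^n,$$
where $\mathcal V$ is a weak limit of the matrix-valued measures
$\rho^{1-n/2}\sum_j\rho_j^{n-2}\Gamma_j\delta_{p_j}$.

The coefficient $\rho^{1-n/2}\rho_j^{n-2}$ is comparable to the dilated volume of $V_j$. Hence
$\mathcal V$ is a bounded function with symmetric values. If $p_i$ is marked and $p_j$ is an unmarked
point nearby, the kernels of $\Gamma_i$ and $\Gamma_j$ in the normal space make an angle of at least
$\pi/4$. Therefore $\mathcal V\geq c>0$ on the normal space of $\R^n$. It follows that
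$\Delta|v|^2\geq2c|v|^2$. As $v$ is bounded, $v=0$.

Now \eqref{near}, the limits $J_0=0$ on the necks, and the bound $|u|\leq C(\rho/R)^{n-2}$ on the wings
show that $\sup|u|\to0$.
\end{proof}

\subsection{Nondegenerate models}

\begin{thm}\label{smooth}
Let $M$ be a closed $n$-manifold and let $N\geq(2n+1)(n^2+1)$. There is a nondegenerate, properly
embedded minimal submanifold $E\subset\R^N$ with planar ends whose compactification is diffeomorphic to
$M$. It has at least two ends, the planes $P_j+b_j$ are disjoint, and $P_i\cap P_j=0$ for $i\neq j$.
\end{thm}

\begin{proof}
Additional normal directions only contribute decaying harmonic functions to the kernel of $L$, and these
vanish. So we may take $N=(2n+1)(n^2+1)$.

By Lemma \ref{grad}, and Lemma \ref{spring} with $\lambda=0$, we have $\|u\|\leq C\|Lu\|'$ on $\Sigma$
for small $d$. By Lemmas \ref{decay}(b) and \ref{grad}, $L$ is then an isomorphism between our two
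spaces. Put $u_0=-L^{-1}H$. Then $\|u_0\|\leq C_0\rho$. Lemma \ref{spring}, applied to $u_0/\rho$, gives
$|u_0|_2=o(\rho)$, and hence $|\nabla u_0|_1=o(1)$.

Consider the convex set where $\|u\|\leq2C_0\rho$ and $|\nabla u|_1\leq\delta$. We claim that the
Lipschitz constant of $Q$ on it, from $\|\cdot\|$ to $\|\cdot\|'$, tends to zero with $\delta$,
uniformly in $d$. Since $n\geq3$,
$$\rho R^{-1}w_1^2\leq C(\rho/R)\,w_0 .$$
So by \eqref{Q} the region $R\geq T\rho$ contributes at most $C/T$ to the Lipschitz constant. The
region $R\leq T\rho$ contributes at most $C(T)\delta$. This proves the claim.

In particular $\|Q(u_0)\|'=o(\rho)$, and $v\mapsto-L^{-1}Q(u_0+v)$ is a contraction of the ball
$\|v\|\leq\delta'\rho$ for a small fixed $\delta'$. Its fixed point satisfies $\|v\|=o(\rho)$. The graph
$E$ of $u=u_0+v$ is minimal. We have $|u|=o(\rho)$ and $|\nabla u|=o(1)$, so $E$ is embedded by Lemma
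\ref{approx}(b). On the wings $|u|_2=O(R^{2-n})$. By interior estimates $E$ has planar ends, with the
same asymptotic planes and the same compactification as $\Sigma$.

Finally, the derivative $L+DQ(u)$ of $\cH$ at $u$ is invertible. A decaying Jacobi field on $E$ is
$O(R^{2-n})$ by Lemma \ref{decay}(a). After adding a field tangent to $E$ it becomes normal to $\Sigma$,
and it then lies in the kernel of this derivative. So it vanishes.
\end{proof}

\section{Singular case}\label{SS}

From now on $E$ is a fixed submanifold as in Theorem \ref{smooth}, with Jacobi operator $L_E$, and
constants may depend on it. We begin with the two model operators, then construct the singular
submanifold, and end with some applications.

\subsection{Two lemmas}
The essential spectrum of $L_E$ on $L^2$ is $(-\infty,0]$. Since $|A|^2=O(\br^{-2n})$, Hardy's
inequality on the ends shows that there are only finitely many positive eigenvalues
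$\lambda_1,\dots,\lambda_I$. Their orthonormal eigenfields $\phi_1,\dots,\phi_I$ decay exponentially.
They give the oscillating solutions $\cos(\sqrt{\lambda_k}s)\phi_k$ of $(\partial_s^2+L_E)u=0$. Call a
normal field on $\R\times E$ \emph{reduced} if it is $L^2(E)$-orthogonal to all $\phi_k$ for every $s$.
We use $\br$ as scale function on $\R\times E$.

\begin{lem}\label{cyl}
If $F$ is reduced and $|F|_0\leq\br^{-5/2}$, there is a unique reduced $u=\mathcal RF$ with
$(\partial_s^2+L_E)u=F$ and $u=O(\br^{-1/2})$. It satisfies $|u|_2\leq C\br^{-1/2}$.
\end{lem}

\begin{proof}
Suppose first that $F=0$. Let $g$ be a smooth compactly supported normal field on $E$, and let $g'$ be
its projection to the orthogonal complement of the $\phi_k$. On that complement $L_E\leq0$. For
$\omega\neq0$ the field $v_\omega=(L_E-\omega^2)^{-1}g'$ is therefore defined, decays exponentially and
depends smoothly on $\omega$. For $\beta\in C_c^\infty(\R-0)$, test the equation with the rapidly
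decreasing field $\int\beta(\omega)e^{i\omega s}v_\omega\,d\omega$. This shows that the Fourier
transform of the bounded function $s\mapsto\int_E\langle u,g\rangle$ is supported at $0$. So $u$ does
not depend on $s$, and $u=0$ by nondegeneracy.

Next let $u$ be a solution for a general $F$, and put $m=\sup\br^{1/2}|u|$. Far out on the ends
$\Delta|x|^{-1/2}\leq-c|x|^{-5/2}$, and $|A|^2|u|$ is an arbitrarily small multiple of $m|x|^{-5/2}$.
By \eqref{kato} and the maximum principle,
$$m\leq C\sup\br^{5/2}|F|+C\sup_{\R\times E_1}|u|$$
for a fixed compact set $E_1$. If $m\leq C\sup\br^{5/2}|F|_0$ failed, translation in $s$ and compactness
would give a nonzero reduced solution with $F=0$. So this bound holds, and Schauder estimates bound
$|u|_2$.

Solutions exist for $F=e^{i\omega s}g'$. Use $v_\omega$ if $\omega\neq0$, and Lemma \ref{decay}(b) if
$\omega=0$. A general $F$ is a locally uniform limit of finite sums of such fields with uniformly
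bounded norms, as one sees by cutting off, smoothing, extending periodically in $s$ and taking Fej\'er
sums. The a priori bound lets us pass to the limit.
\end{proof}

\begin{lem}\label{flat}
On $\R^{n+1}=\{(y,x)\}$ let $r$ be the distance to the origin and $R$ the distance to the half-line
$\{y\geq0,\ x=0\}$. Let $\tau>0$ not be an integer. There is a linear operator $\mathcal G_\tau$ such
that, if $|f|\leq r^{\tau-2}(r/R)^{3/2}$, then $\Delta\mathcal G_\tau f=f$ and
$|\mathcal G_\tau f|\leq C_\tau r^\tau$. If $r\partial_rf$ obeys a bound of the same form, then
$r\partial_r\mathcal G_\tau f=\mathcal G_\tau(r\partial_r+2)f$.
\end{lem}

\begin{proof}
From the Newton kernel at $z-z'$ subtract its Taylor polynomial in $z$ at $z=0$ of degree
$\lfloor\tau\rfloor$, which is harmonic. Integrate $f(z')$ against the result. The kernel is
homogeneous, which gives the last assertion and reduces the bound to $|z|=1$. The subtracted terms are
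integrable near $z'=0$ because $\lfloor\tau\rfloor<\tau$. The remainder is integrable at infinity because
$\lfloor\tau\rfloor+1>\tau$. The Newton potential of $|x|^{-3/2}$ over a bounded set is bounded because
$3/2<2<n$.
\end{proof}

\subsection{A realization result}

\begin{thm}\label{main}
Let $M$ be a closed smooth manifold of dimension $n\geq3$. Let $o$ be a point of a smooth Riemannian
manifold $(X,g)$ of dimension $N+1>(2n+1)(n^2+1)$, for instance the origin of flat $\R^{N+1}$. Then a
small ball about $o$ contains a minimal submanifold $S$ with link $M$ at $o$.

With multiplicity one, $S$ is a stationary integral varifold whose singular set is $\{o\}$. Its tangent
cone at $o$ is unique. It is a multiplicity one union of finitely many $(n+1)$-planes, any two of which
meet exactly in one common line.
\end{thm}

The proof takes up this subsection and the next two. We use normal coordinates $\R\times\R^N$ at $o$,
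with first coordinate $y$, and the notation of Definition \ref{ends} with $R_1$ large. On $\R\times P_j$
minus the origin put
$$\eta=1-\chi\big(|x|/R_1y^2\big),\quad \psi=\chi(|x|/y)\quad\text{for }y>0,\qquad
\eta=1,\quad\psi=0\quad\text{for }y\leq0.$$
The first approximation $S_0$ is defined in a small punctured ball. Its \emph{core} consists of the
points $(y,y^2\xi)$ with $y>0$ and $\xi$ in the compact part of $E$. There we set $\eta=0$ and $\psi=1$.
Its $j$-th \emph{sheet} is the graph of
\begin{equation}\label{G}
G_j=\Big(y^2-\eta\frac{|x|^2}n\Big)b_j+\psi\,y^2q_j(x/y^2)
\end{equation}
over $\R\times P_j$ minus $\{y>0,\ |x|<R_1y^2\}$. The term $|x|^2/n$ is there because $y^2-|x|^2/n$ is
harmonic.

Let $r$ be the Euclidean distance to the origin. Let $R=y^2$ on the core, and on the sheets let $R$ be
as in Lemma \ref{flat}. This is a scale function, and $cr^2\leq R\leq r$. The \emph{inner region}
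consists of the core and the parts of the sheets with $|x|<4y$. It has coordinates $s=1/y$ and
$\xi\in E$, where on a sheet $\xi$ is the point of the $j$-th end over $x/y^2$. There $R$ is comparable
to $y^2\br$, and $R/r$ to $\br/s$.

We need to record that everything varies slowly along the axis. Let $Z$ be a vector field on $S_0$ equal
to $y\partial_y$ at fixed $\xi$ on the core and to $y\partial_y+x\cdot\partial_x$ on the sheets, patched
by $\eta$. Write $u=O_*(w)$ if $|Z^iu|_k\leq C_{ik}w$ for all $i$ and $k$. In the inner region the two
vector fields differ by $x\cdot\partial_x$, which has length comparable to $R$. So either may be used
there. For second order operators we say that $L$ \emph{equals $L'$ with error $w$} if
$L-L'=a_2\nabla^2+a_1\nabla+a_0$ with $a_i=O_*(R^{i-2}w)$. Nearby normal spaces are identified by
orthogonal projection.

In this section $\cH=H+L+Q$ is defined with the mean curvature for the metric $g$. Normal fields and
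projections remain Euclidean. Since $g_{ab}=\delta_{ab}+O(r^2)$, this changes $H$ by $O_*(r^2/R)$ and
changes $L$ with error $r^2$. Estimate \eqref{Q} takes the form
\begin{equation}\label{Q2}
|Q(u)-Q(v)|_0\leq CR^{-3}\big(|u|_2+|v|_2\big)|u-v|_2 .
\end{equation}
The tangent plane of $S_0$ is $O_*(1)$ and $A=O_*(R^{-1})$. So the same product rule holds for $O_*$
bounds.

\begin{lem}\label{S0}
On $S_0$ the following hold.

(a) $H=O_*(r^2/R)$.

(b) In the inner region $L$ equals $y^{-4}(\partial_s^2+L_E)$ with error $R/r$.

(c) On the sheets $L$ equals the flat Laplacian with error $r^2/R$.
\end{lem}

\begin{proof}
By the preceding remarks we may assume that $g$ is flat. Applying $Z$ does not change the size of any
term below.

(a) Where $\xi$ is bounded, the immersion $\Phi=(y,y^2\xi)$ has inverse metric $g^{yy}=O(1)$,
$g^{yi}=O(y^{-1})$ and $g^{ik}=y^{-4}(g_E^{ik}+O(y^2))$. Its second derivatives are $\Phi_{yy}=O(1)$,
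$\Phi_{yi}=O(y)$ and $\Phi_{ik}=O(y^2)$. The vector $g_E^{ik}\Phi_{ik}$ is tangent because $E$ is
minimal. So $H=O(1)$, and the term $\eta|x|^2b_j/n$ adds $O(1)$. This is the claim where $R\leq Cr^2$.

Where $\eta=1$, write $G_j=p+\psi q$, with $p$ the harmonic polynomial and $q=y^2q_j(x/y^2)$. We must
bound $g^{ab}\partial_a\partial_bG_j$. Put $\sigma=r^2/R$. On the support of $\psi$ we have
$|\partial_y^i\partial_x^kq|\leq C\sigma r^{2-i}R^{-k}$. The terms with $\nabla^2p$ sum to
$O(|\nabla G_j|^2)=O(\sigma)$. Where $\psi\neq1$, $R$ is comparable to $r$ and
$\nabla^2(\psi q)=O(\sigma)$. Where $\psi=1$, we have $q_{yy}=O(\sigma)$. Also $g^{yi}=O(r)$, so
$g^{yi}q_{yi}=O(\sigma^2)$. Finally $g^{ik}$ differs by $O(R)$ from the inverse metric of the minimal
graph $q(y,\cdot)$, so $g^{ik}q_{ik}=O(\sigma^2)$.

(b) Dilate by $R^{-1}$ about a point with $y=y_0$. Up to a rigid motion, the parametrizations of $S_0$
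and of $y_0^2(\R\times E)$ by $(s,\xi)$ then differ by $O(R/r)$ in every $C^k$ norm.

(c) This follows from $\nabla G_j=O_*(r^2/R)$.
\end{proof}

Our weights will be
$$w_\tau=r^\tau(r/R)^{1/2},\qquad \tau>0\text{ not an integer}.$$
For fixed $\tau$, the weight is comparable to $s^{1/2-\tau}\br^{-1/2}$ in the inner region. Errors that
carry an extra factor $R/r$ can be removed on the sheets, as follows.

\begin{lem}\label{sheet}
Let $f$ be supported near $o$, with $|f|_0\leq(R/r)R^{-2}w_\tau$. Put
$\mathcal Sf=\eta\,\mathcal G_\tau(\eta f)$ on each sheet and $\mathcal Sf=0$ on the core. Then
$$|\mathcal Sf|_2\leq C_\tau w_\tau,\qquad |L\mathcal Sf-f|_0\leq C_\tau r^{1/2}R^{-2}w_\tau .$$
The same holds with $O_*$ bounds in the hypothesis and the conclusion.
\end{lem}

\begin{proof}
Lemma \ref{flat} and Schauder estimates give $|\mathcal G_\tau(\eta f)|_2\leq C_\tau r^\tau$. By Lemma
\ref{S0}(c), $|L\mathcal Sf-f|_0\leq C_\tau(r^2/R)R^{-2}r^\tau$. This bound includes the terms supported
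where $\eta\neq1$, since $R$ is comparable to $r^2$ there. Now
$(r^2/R)r^\tau\leq C(r^2/R)^{1/2}r^\tau=Cr^{1/2}w_\tau$. The $O_*$ version follows from the last
assertion of Lemma \ref{flat}.
\end{proof}

\begin{lem}\label{formal}
There is a normal field $u_*=O_*(w_{23/8})$ on $S_0$ such that $\cH(u_*)=O_*(r^\tau)$ near $o$ for every
$\tau$.
\end{lem}

\begin{proof}
Let $f=O_*(R^{-2}w_\tau)$, cut off to a fixed neighborhood of $o$. Apply Lemma \ref{decay}(b) for each
$y$ separately, and put $u'=\psi\,y^4L_E^{-1}(\psi f)$. The operator $L_E^{-1}$ commutes with
$y\partial_y$, so $u'=O_*(w_\tau)$. Since $\partial_s=-y\cdot y\partial_y$, we get
$y^{-4}\partial_s^2u'=O_*(r^{-2}w_\tau)$. Where $\psi\neq1$, $R$ is comparable to $r$. Lemma
\ref{S0}(b) therefore gives $f-Lu'=O_*((R/r)R^{-2}w_\tau)$. By Lemma \ref{sheet}, the field
$u=u'+\mathcal S(f-Lu')$ satisfies
\begin{equation}\label{gain}
u=O_*(w_\tau),\qquad Lu-f=O_*(R^{-2}w_{\tau+1/2}).
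\end{equation}

Let $\tau_i=\frac{23}8+\frac i4$. By Lemma \ref{S0}(a), $\cH(0)=O_*(R^{-2}w_{\tau_0})$. Suppose
$U_i=O_*(w_{\tau_0})$ and $\cH(U_i)=O_*(R^{-2}w_{\tau_i})$. Apply \eqref{gain} to $f=-\cH(U_i)$ to get
$u_i$, and put $U_{i+1}=U_i+u_i$. Since
\begin{equation}\label{small}
w_{23/8}\leq Cr^{19/8}\leq Cr^{3/8}R,
\end{equation}
we have $Q(U_{i+1})-Q(U_i)=O_*(r^{3/8}R^{-2}w_{\tau_i})$. So
$\cH(U_{i+1})=O_*(R^{-2}w_{\tau_{i+1}})$. Starting from $U_0=0$ we obtain all the $u_i$. As in Borel's
lemma, put $u_*=\sum\chi(r/\varepsilon_i)u_i$ with $\varepsilon_i\to0$ fast enough. Then
$u_*-U_i=O_*(w_{\tau_i})$ near $o$ for every $i$, and the lemma follows.
\end{proof}

\subsection{The oscillating modes}
Let $S_1$ be the graph of $u_*$. We identify it with $S_0$ and keep the functions $r,R,s,\xi$. Write
$\cH_1=H_1+L_1+Q_1$ for its mean curvature operator. Then $|H_1|_0=O(r^\tau)$ for all $\tau$. By
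\eqref{small}, $L_1$ equals $L$ with error $r^{3/8}$. For small $\varepsilon>0$ put
$$\|f\|_\tau=\sup_{r<3\varepsilon}\frac{R^2|f|_0}{w_\tau}.$$
Below, $C$ does not depend on $\tau$, while $C_\tau$ may. The radius $\varepsilon$ is small depending on
$\tau$, and $o(1)$ refers to $\varepsilon\to0$ with $\tau$ fixed.

\begin{lem}\label{inverse}
Let $\tau$ be large and not an integer. There is a linear operator $\mathcal P$, defined on fields $f$
supported in $\{r\leq2\varepsilon\}$, such that on $\{r<3\varepsilon\}$
$$|\mathcal Pf|_2\leq C_\tau r^{-1}w_\tau\|f\|_\tau,\qquad
\|L_1\mathcal Pf-f\|_\tau\leq\Big(\frac C\tau+o(1)\Big)\|f\|_\tau .$$
\end{lem}

\begin{proof}
Let $\|f\|_\tau=1$. Regard $F=y^4\psi f$ as a field on $\R\times E$, and put
$F_k(s)=\int_E\langle F,\phi_k\rangle$. We have $|F|_0\leq C_\tau s^{1/2-\tau}\br^{-5/2}$. Where
$|\xi|\leq\sqrt s$ we have $r/y=1+o(1)$, so there the constant does not depend on $\tau$. The $\phi_k$
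decay exponentially. Hence, on unit intervals,
\begin{equation}\label{Fk}
\|F_k\|_{C^{0,1/2}}\leq Cs^{1/2-\tau}.
\end{equation}

\textbf{Step One: the components $F_k\phi_k$.}
Solving for these loses a factor $s$, so an error $r^{3/8}$ in the operator is too large. We use the
eigenfields of the perturbed slices instead. Let $u_*'$ be the $\R^N$ component of $u_*$, and let $E_s$
be the immersion
$$\xi\mapsto\xi+\chi(|\xi|/\sqrt s)\,s^2u_*'(s,\xi)$$
of $E$. It differs from $E$ by $O(s^{-3/8})$ in every $C^k$ norm. Its $s$-derivatives are $O(1/s)$,
because the bound on $u_*$ is an $O_*$ bound.

The Euclidean Jacobi operator $L_{E_s}$ is self-adjoint and is a small perturbation of $L_E$. Take its
Riesz projection for a contour in the right half-plane around $\lambda_1,\dots,\lambda_I$. For small
$c>0$ the resolvents on this contour are bounded on Sobolev spaces with weight $e^{c\br}$. Project the
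$\phi_k$ and orthonormalize. This gives fields $\phi_{k,s}$ and a symmetric matrix $\Lambda(s)$ with
$$L_{E_s}\phi_{k,s}=\sum_l\Lambda_{kl}\phi_{l,s},\qquad
\Lambda\to\operatorname{diag}(\lambda_k),\qquad \Lambda'=O(1/s).$$
Moreover $\phi_{k,s}-\phi_k=o(1)e^{-c|\xi|}$, and the $s$-derivatives of $\phi_{k,s}$ are
$O(e^{-c|\xi|}/s)$. The same holds for their $\xi$-derivatives.

Let $a(s)\in\R^I$ solve $a''+\Lambda a=(F_k)_k$ with zero data at $s=\infty$. The quantity
$\mathcal E=(|a'|^2+\langle\Lambda a,a\rangle)^{1/2}$ satisfies
$|\mathcal E'|\leq|(F_k)_k|+C_1\mathcal E/s$. For $\tau\geq2C_1+3$, \eqref{Fk} and Gronwall's inequality
give
$$\mathcal E(s)\leq C\int_s^\infty(t/s)^{C_1}t^{1/2-\tau}\,dt\leq\frac C\tau s^{3/2-\tau}.$$
The same estimate shows that $a$ exists, as the limit of the solutions with zero data at large finite
$s$. By the equation, $\|a\|_{C^{2,1/2}}\leq C\tau^{-1}s^{3/2-\tau}$ on unit intervals. Let $v_0$ be the
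part normal to $S_1$ of
$$\chi(2|\xi|/\sqrt s)\sum_ka_k\phi_{k,s}.$$
Then $|v_0|_2\leq C_\tau r^{-1}w_\tau$.

Consider a unit ball about a point $(s_0,\xi)$ with $|\xi|\leq\sqrt{s_0}$. On it, $S_1$ dilated by
$s_0^2$ differs from $\R\times E_{s_0}$ by $O(\br/s_0)$ in every $C^k$ norm, up to a rigid motion. Indeed
the change of the factor $y^2$ contributes $\br/s$, and the term $\eta|x|^2b_j/n$ contributes
$\br^2/s^2$. The change of $s^2u_*'$ is $O(1/s)$. The $y$ component of $s^2u_*$ is also $O(1/s)$, since
$\partial_y$ makes an angle $O(1/s)$ with $S_0$. So on this ball $y^4L_1$ differs from
$\partial_s^2+L_{E_{s_0}}$ by an operator with coefficients $O(\br/s)$. The factor $1/s$ makes up for
the loss in $a$, and the cutoff gives only exponentially small terms. Therefore
$$y^4L_1v_0-\psi\sum_kF_k\phi_k$$
has $C^{0,1/2}$ norm at most $(C/\tau+o(1))s^{1/2-\tau}e^{-c|\xi|/2}$ on unit balls. As $r\geq y$, the
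field $f_0=y^{-4}\psi\sum F_k\phi_k$ satisfies
\begin{equation}\label{one}
\|L_1v_0-f_0\|_\tau\leq C/\tau+o(1).
\end{equation}

\textbf{Step Two: the remaining part.}
The field $F'=F-\sum F_k\phi_k$ is reduced. Take a dyadic partition of unity $\{\beta_i(s)\}$, and
dyadic cutoff functions $\tilde\beta_i$ equal to one on the support of $\beta_i$. With $\mathcal R$ from
Lemma \ref{cyl}, put
$$v_1=\psi\sum_i\tilde\beta_i\,\mathcal R(\beta_iF').$$
Then $|v_1|_2\leq C_\tau w_\tau$. Derivatives of $\tilde\beta_i$ and $\psi$ produce errors of relative
size $\br/s$, which is comparable to $R/r$. So by Lemma \ref{S0}(b) the field $f_1=f-f_0-Lv_1$ satisfies
$|f_1|_0\leq C_\tau(R/r)R^{-2}w_\tau$. It is supported in $\{r\leq C\varepsilon\}$. Put
$v_2=\mathcal Sf_1$. Lemma \ref{sheet}, and the fact that $L_1$ equals $L$ with error $r^{3/8}$, give
$$\|L_1(v_1+v_2)-(f-f_0)\|_\tau=o(1).$$
Together with \eqref{one}, this proves the lemma with $\mathcal Pf=v_0+v_1+v_2$.
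\end{proof}

\subsection{Proof of Theorem \ref{main}}
Consider the Banach space of fields supported in $\{r\leq2\varepsilon\}$ with $\|f\|_\tau<\infty$, and
on its unit ball the map
$$f\longmapsto-\chi(r/\varepsilon)\big(H_1+(L_1\mathcal Pf-f)+Q_1(\mathcal Pf)\big).$$
Multiplication by $\chi(r/\varepsilon)$ has norm bounded independently of $\tau$ and $\varepsilon$. Fix
a non-integer $\tau>5$ so large that the middle term has norm at most $1/4$ for small $\varepsilon$. We
have $\|H_1\|_\tau=o(1)$. By \eqref{Q2} the last term has Lipschitz constant at most
$$C_\tau\sup_{r<3\varepsilon}R^{-1}r^{-1}w_\tau\leq C_\tau\varepsilon^{\tau-9/2}.$$
So for small $\varepsilon$ the map is a contraction of the unit ball. Its fixed point satisfies
$\cH_1(\mathcal Pf)=0$ on $\{r<\varepsilon\}$. The graph of $\mathcal Pf$ is therefore minimal, and it is
smooth by elliptic regularity. Let $S$ be its union with $o$, restricted to a smaller ball. By
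\eqref{small}, $S-o$ is obtained from $S_0$ by a displacement $u$ with
\begin{equation}\label{disp}
|u|\leq Cr^{19/8},\qquad |\nabla u|\leq Cr^{3/8}.
\end{equation}

\textbf{Embeddedness.}
For a point $(y,z)\in S_0$ put $t=y^2+|z|$, so that $t\geq cr^2$. Take points of $S_0$ tending to $o$,
and dilate about them by $t^{-1}$. Along a subsequence $S_0$ converges smoothly near the base point,
with multiplicity one, to a translated dilate of one of
$$\R\times E,\qquad \bigcup_j\R\times(P_j+b_j),\qquad \bigcup_j\R\times P_j .$$
In the last case the base point is off the axis. By Theorem \ref{smooth} each limit is embedded near the
base point. So near $o$, points of $S_0$ at Euclidean distance at most $ct$ have intrinsic distance at
most twice their Euclidean distance. By \eqref{disp}, $|u|=o(t)$ and $|\nabla u|=o(1)$. Hence $S-o$ is
embedded near $o$.

\textbf{The link.}
Applied to the position vector of $S_0$, the tangent field $Z$ gives the position vector up to $O(r^2)$.
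By \eqref{disp}, small spheres about $o$ are therefore transverse to all the immersions $x+\lambda u(x)$,
$0\leq\lambda\leq1$. So $S$ and $S_0$ have diffeomorphic links. The link of $S_0$ consists of the compact
part of $E$ and, for each $j$, a sphere in $\R\times P_j$ with a small cap about the positive $y$ axis
removed. They are joined along the spheres of directions in $P_j$. This is the compactification of $E$,
which is $M$.

\textbf{The tangent cone.}
By \eqref{G} and \eqref{disp}, the dilates of the $j$-th sheet converge in $C^1$ to $\R\times P_j$ away
from the positive axis. The sheets are uniformly Lipschitz graphs, and the core has volume
$O(r^{2n+1})$ in the ball of radius $r$. So the dilates of $S$ converge as varifolds to
$\bigcup_j\R\times P_j$ with multiplicity one. There are at least two planes, so $o$ is a singular
point. The volume of $S$ in the ball of radius $r$ is $O(r^{n+1})$. Cutting off a test vector field near
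$o$ then shows that $S$ is stationary across $o$. \qed

\subsection{Further applications}
The local examples can be closed up. As in \cite{Z}, the metric is changed only away from the singular
points.

\begin{cor}\label{global}
Let $W$ be a compact manifold of dimension $n+1\geq4$ whose boundary is the disjoint union of nonempty
closed manifolds $M_1,\dots,M_l$. Let $\widehat W$ be obtained by attaching a cone to each $M_i$. Let
$(X,g)$ be a Riemannian manifold of dimension greater than $(2n+1)(n^2+1)$. Then $X$ contains a copy of
$\widehat W$ which is singular exactly at the $l$ vertices and is stationary for a smooth metric
conformal to $g$. This metric equals $g$ near the vertices.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the $M_i$ in $l$ disjoint small balls inside one coordinate ball. The
complement of the small balls in the coordinate ball is $(\dim X-2)$-connected, and $\dim X>2\dim W$. By
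general position the $l$ pieces extend to an embedded copy of $\widehat W$. Its mean curvature $H$ has
compact support in the regular part. Using a tubular neighborhood, choose a smooth function $\varphi$
which vanishes near the vertices and has normal gradient $H/(n+1)$ along $\widehat W$. For the metric
$e^{2\varphi}g$ the mean curvature is $e^{-2\varphi}(H-(n+1)\nabla^\perp\varphi)=0$.
\end{proof}

\textbf{Example 1:}
Every finitely presented group is the fundamental group of a closed $4$-manifold. So every such group is
the local fundamental group of an isolated singularity of a $5$-dimensional minimal submanifold of
$\R^{154}$.

\medskip
\textbf{Example 2:}
Let $M$ be any exotic sphere of dimension $n\geq7$, whether or not it bounds a parallelizable manifold.
Then $S$ is a topological ball. The smooth structure of $S-o$ does not extend over $o$, since otherwise
$M$ would be $h$-cobordant to the standard sphere.

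\medskip
\textbf{Example 3:}
Every closed $3$-manifold, in particular every hyperbolic or non-orientable one, is the link of an
isolated singularity of a $4$-dimensional minimal submanifold of $\R^{71}$.

\begin{rem}
The necks of \S\ref{neck} are close to the catenoid, which is unstable. So $S$ is unstable in every
neighborhood of $o$ and cannot be calibrated there. This is why Corollary \ref{global} gives stationary
varieties, and not homologically mass-minimizing ones as in \cite[Theorem 4.6]{Z}. The assumption
$n\geq3$ is used for the finite height and positive capacity of the necks. We have made no attempt to
lower $N$.
\end{rem}

\textbf{Question:}
Is every closed oriented manifold the link of an isolated singularity of an area-minimizing integral
current?

\end{document}
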